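\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\prg}{\mathsf{PRG}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\col}{\mathrm{col}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}

\title{Shorter seeds for Fourier shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator that fools $(m,n)$-Fourier shapes with error $\eps$ and has seed-length $O(\log(mn)+\log(1/\eps)\log\log(1/\eps))$. This improves on the bound $O(\log(mn/\eps)(\log\log(mn/\eps))^2)$ of Gopalan, Kane and Meka, and is optimal in $m$ and $n$. The same generator fools halfspaces. If seeds may carry signed weights, we reach the optimal seed-length $O(\log(mn/\eps))$, with weights bounded by an arbitrarily small power of $1/\eps$.

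We do not reach the optimal seed-length without weights. We show instead that our bound is tight among generators whose error has a low-degree sum-of-squares certificate, as ours does.
\end{abstract}

\section{Introduction}

How many random bits does it take to fool a computation that reads its input once and has little memory? For read-once branching programs of polynomial width, $O(\log n)$ bits suffice non-constructively, while the best explicit pseudorandom generators ($\prg$s) still need the $O(\log^2 n)$ bits of Nisan \cite{Nis92}. A proof of $\mathsf{L}=\mathsf{BPL}$ was recently announced \cite{OAI26}, but it does not proceed by building a generator (see \cite{CDG26}). A gap remains even for programs that only add up functions of separate inputs. We narrow the gap for these programs, and close it when signed weights are allowed.

\subsection{Fourier shapes}

Gopalan, Kane and Meka \cite{GKM15} identified the class of tests that governs such sums. Let $\C_1$ be the closed unit disk. Throughout, $m,n\ge2$ and $\eps\le 1/4$.

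\begin{definition}
An \emph{$(m,n)$-Fourier shape} is a product $f(x)=\prod_{i=1}^n f_i(x_i)$ of functions $f_i:[m]\to\C_1$. We call $m$ its alphabet size and $n$ its dimension.
\end{definition}

We consider both ordinary generators and the weighted generators of Braverman, Cohen and Garg \cite{BCG20}.

\begin{definition}
A \emph{weighted $\prg$} with seed-length $r$ is a pair of maps $\calG:\zo^r\to[m]^n$ and $w:\zo^r\to\R$. It \emph{fools} $f$ with error $\eps$ if, for uniform $s$ and $x$,
\[
\Big|\E_{s}[w(s)f(\calG(s))]-\E_{x}[f(x)]\Big|\le\eps .
\]
It is \emph{$K$-bounded} if $|w|\le K$, and it is a \emph{$\prg$} if $w\equiv1$. It is \emph{explicit} if $w(s)$ and each symbol of $\calG(s)$ can be computed in time polynomial in $\log(mn/\eps)$.
\end{definition}

For any real functions $g_i$, the function $\exp(2\pi \mathrm{i}\,\alpha\sum_i g_i(x_i))$ is a Fourier shape. Through Fourier inversion, a generator for shapes therefore also handles the following classes \cite{GKM15}.

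\paragraph{Halfspaces.} A \emph{generalized halfspace} over $[m]^n$ is the indicator of $\sum_i g_i(x_i)\ge\theta$, with $g_i:[m]\to\R$. For $m=2$ these are the usual halfspaces. They include the tail events in the Chernoff--Hoeffding bound.

\paragraph{Modular tests and combinatorial shapes.} A \emph{modular test} is a Boolean function of $\sum_i a_ix_i \bmod M$, for $x\in\zo^n$ and integers $a_i$. A \emph{combinatorial shape} \cite{GMRZ13} is a Boolean function of $\sum_i g_i(x_i)$, with $g_i:[m]\to\zo$. Combinatorial rectangles are a special case.

\subsection{Our results}

The main theorem of \cite{GKM15} fools Fourier shapes with seed-length $O(\log(mn/\eps)(\log\log(mn/\eps))^2)$, and we know of no later improvement. We prove the following.

\begin{thm}\label{thm:main}
There is an explicit $\prg$ that fools $(m,n)$-Fourier shapes with error $\eps$ and has seed-length
\[
O\big(\log(mn)+\log(1/\eps)\log\log(1/\eps)\big).
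\]
If $m$ is a power of two, the factor $\log\log(1/\eps)$ can be replaced by $\log\log\min\{mn,1/\eps\}$.
\end{thm}

The best possible seed-length is $\Theta(\log(mn/\eps))$, with or without weights.\footnote{Let $m$ be a power of two and $\eps\ge m^{-n}$, and suppose there are $Z$ distinct outputs. Then $Z\ge m/2$, or a set of first symbols of measure above $1/2$ is missed. Also $Z\ge n$, or some nontrivial parity agrees with the constant $1$ on all outputs. Finally $Z\ge 1/(2\eps)$, since every subcube of volume in $(\eps,2\eps]$ must be hit.} Theorem~\ref{thm:main} attains it when $\log(1/\eps)=O(\log(mn)/\log\log(mn))$. With weights we attain it for all parameters, by taking $\gamma$ constant in the next theorem.

\begin{thm}\label{thm:weighted}
For every $\gamma\in(0,1]$ there is an explicit $\eps^{-\gamma}$-bounded weighted $\prg$ that fools $(m,n)$-Fourier shapes with error $\eps$ and has seed-length
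\[
O\big(\log(mn)+\log(1/\eps)\log(2/\gamma)\big).
\]
\end{thm}

Whether an explicit \emph{unweighted} $\prg$ can have seed-length $O(\log(mn/\eps))$ for all parameters remains open. Our third theorem shows that a proof would need a different kind of argument. Describe a $\pm1$-valued shape by variables $\phi_{i,a}=f_i(a)$. The error of a $\prg$ $\calG$ on this shape is the polynomial
\[
\Delta_{\calG}(\phi)=\E_s\prod_{i}\phi_{i,\calG(s)_i}-\E_x\prod_i\phi_{i,x_i}.
\]
A \emph{degree-$d$ certificate for error $\eps$} is an identity $\eps-\Delta_{\calG}=\sum_l p_l^2$ on $\{\pm1\}^{mn}$, where the $p_l$ are real polynomials of degree at most $d$. Proofs built from expansions and the Cauchy--Schwarz inequality typically yield such certificates.

\begin{thm}\label{thm:sos}
\begin{enumerate}
\item The generator of Theorem~\ref{thm:main} has a degree-$n$ certificate for error $\eps$.
\item Let $L$ be a large integer, $m=1/\eps=2^L$ and $n\ge L^{1/3}$. Every $\prg$ with a degree-$2^{\sqrt L}$ certificate for error $\eps$ has seed-length $\Omega(L\log L)$.
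\end{enumerate}
\end{thm}

For $L^{1/3}\le n\le 2^{\sqrt L}$ the upper and lower bounds match. We next list some corollaries, beginning with halfspaces.

\begin{cor}\label{cor:half}
The generator of Theorem~\ref{thm:main} fools generalized halfspaces over $[m]^n$ with error $\eps$. In particular, halfspaces over $\zo^n$ have an explicit $\prg$ with seed-length
\[
O\big(\log n+\log(1/\eps)\log\log\min\{2n,1/\eps\}\big).
\]
\end{cor}

The earlier bounds for halfspaces over $\zo^n$ were $O(\log n+\log^2(1/\eps))$ \cite{MZ13} and the bound of \cite{GKM15}. Corollary~\ref{cor:half} improves on both.

\begin{cor}\label{cor:mod}
There are explicit $\prg$s with error $\eps$ and seed-length $O(\log n+\log(M/\eps)\log\log(M/\eps))$ for modular tests with moduli at most $M$, and $O(\log m+\log(n/\eps)\log\log(n/\eps))$ for combinatorial shapes.
\end{cor}

Each bound saves a $\log\log$ factor over \cite{GKM15}. For fixed $M$, Krak \cite{Kra26} has obtained $O_M(\log(n/\eps))$, extending \cite{LRTV09}. Our bound is of interest when $M$ grows.

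\begin{cor}\label{cor:weighted}
There are explicit weighted $\prg$s with error $\eps$ and seed-length $O(\log(mn/\eps))$ for generalized halfspaces and for combinatorial shapes, and $O(\log(Mn/\eps))$ for modular tests with moduli at most $M$.
\end{cor}

Thus one fixed weighted set of polynomially many points gives the volume of every halfspace to within polynomially small error.

\subsection{Other related work}

The first bound in Theorem~\ref{thm:main} was known for combinatorial rectangles, by combining Gopalan and Yehudayoff \cite{GY14} with Lu \cite{Lu02}. Even for rectangles, logarithmic seed-length with polynomially small error is open; see \cite{CHL25}. Kothari and Meka \cite{KM15} obtained the same bound for spherical caps. Hitting sets of polynomial size were known for rectangles, halfspaces and combinatorial shapes \cite{LLSZ97,RS10,BDS12}. A weighted $\prg$ is a stronger object than a hitting set.

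Reductions that shrink the dimension and alphabet go back to \cite{ASWZ96,Lu02}. Iterating them with increasing independence is the method of \cite{KMN11,CRSW13,GMRTV12,GKM15}. Our main lemma uses a decomposition of Forbes and Kelley \cite{FK18}, in the spirit of the ``bounded independence plus noise'' approach \cite{HLV18}. Subsampling at geometrically spaced rates appears in \cite{NN93} and in \cite{GKM15}.

Our error-squaring step is one round of the Richardson iteration used for weighted generators in \cite{CDRST21,PV21,Hoz21}. Cheng and Wu \cite{CW25} iterate weighted reductions and get optimal seed-length for permutation programs of length $2^{O(\sqrt{\log(1/\eps)})}$. Lower bounds for spectral analyses of the generator of \cite{INW94} appear in \cite{HPV24}. Theorem~\ref{thm:sos} applies to all generators, and its last step is the argument of Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}.

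\section{Proof overview}

The generator of \cite{GKM15} repeatedly takes the square root of the dimension. One $\log\log$ factor counts these rounds. The other is paid inside each round, to shrink the alphabet again and to handle shapes of high variance separately. We replace the whole round by one step that has neither cost.

\subsection{Reducing the alphabet and the dimension together}

We hash the coordinates into buckets using a function $h$, give each bucket $b$ a short symbol $y_b$, and give each coordinate $i$ a random table $H_i$. The output is $x_i=H_i(y_{h(i)})$. Once $h$ and the tables are fixed, $f$ is a smaller Fourier shape in $y$.

Write each $f_i$ as its mean plus a fluctuation, and expand the product in bucket order, stopping at the $k$th fluctuation. The error is small provided the first $k$ fluctuations lie in many different buckets. With buckets of equal size this fails for shapes of high variance, since all $k$ fall in the first bucket. We therefore arrange the buckets in levels of geometrically increasing size. The first $k$ elements of \emph{every} set are then well spread, and no case analysis on the variance is needed.

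\subsection{Using weights}

Every round above pays $\log(1/\eps)$ bits, however small the shape has become. With signed weights, a generator with error $\delta$ yields one with error $O(n\delta^2)$. We alternate this step with the reduction. Each successive round then needs only about half as many bits of precision, and the costs form a geometric series.

\subsection{The lower bound}

The coordinates of a generator with a short seed cannot supply much new entropy at every scale. So there is a set $S$ of coordinates that is nearly determined by each of its large subsets. We use this to find many outputs whose restrictions to $S$ form an expanding hypergraph. A low-degree certificate cannot exclude a shape that equals $1$ on all of them.

\section{Preliminaries}\label{sec:prelims}

We use the following conventions.
\begin{itemize}
\item Logarithms are to base two, and $\E f$ is the mean of $f$ under the uniform distribution.
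\item For a shape $f$, we put $\mu_i=\E f_i$ and $\sigma_i^2=\E|f_i-\mu_i|^2$, so $\sigma_i^2+|\mu_i|^2\le1$. Subscripts that describe sets denote products, as in $\mu_S=\prod_{i\in S}\mu_i$ and $f_{>j}=\prod_{i>j}f_i$.
\item A string is \emph{$k$-wise independent} if any $k$ of its symbols are independent and uniform. If $m$ is a power of two and $q\le m$, the $m^2$ affine maps over $\mathbb{F}_m$ give a pairwise independent family of maps $[q]\to[m]$.
\end{itemize}

\begin{definition}
A \emph{reduction} from $(m,n)$-shapes to $(q,t)$-shapes with seed-length $r$ and error $\eps$ assigns to each $s\in\zo^r$ a map $R_s:[q]^t\to[m]^n$ of the form $R_s(y)_i=H_i(y_{h(i)})$, with $h$ and $H_i$ depending on $s$, such that $|\E_{s,y}f(R_s(y))-\E f|\le\eps$ for every $(m,n)$-shape $f$.
\end{definition}

Each $f\circ R_s$ is a $(q,t)$-shape. So a reduction can be composed with another reduction or with a weighted $\prg$, using independent seeds. Errors and seed-lengths add, and the weights do not change.

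We will often \emph{pad}. For $m'\ge m$ and $n'\ge n$, taking symbols modulo $m$ and dropping coordinates reduces $(m,n)$-shapes to $(m',n')$-shapes with no seed. The output is uniform if $m$ divides $m'$. Otherwise it is within statistical distance $mn/m'$ of uniform, and the error is at most $2mn/m'$.

\subsection{Basic results}

The first fact follows from \cite{NN93,AGHP92,AGM03}. A proof is in Appendix~\ref{app}.

\begin{fact}\label{fact:kwise}
Let $q$ be a power of two, $k\le n$ and $\xi\in(0,1)$. With $O(k\log(2qn/k)+\log(n/\xi))$ bits one can explicitly sample a string in $[q]^n$ that is within statistical distance $\xi$ of a $k$-wise independent string.
\end{fact}

The second follows by powering the expanders of \cite{GG81}.

\begin{fact}\label{fact:exp}
Let $N$ be a power of two and $\beta\in(0,1/2]$. There are a power of two $D=\beta^{-O(1)}$ and a map $\Gamma:[N]\times[D]\to[N]$, computable in time polynomial in $\log(N/\beta)$, such that for all $u,v:[N]\to\C$,
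\[
\Big|\E_{i,\rho}\big[u(i)\,v(\Gamma(i,\rho))\big]-\E u\cdot\E v\Big|\le\beta\,(\E|u|^2)^{1/2}(\E|v|^2)^{1/2}.
\]
\end{fact}

\begin{fact}[\cite{BR94}]\label{fact:tail}
Let $k\ge4$ be even. Let $Z$ be a sum of $[0,1]$-valued random variables, any $k$ of which are independent, and let $\mu=\E Z$. Then $\Pr[|Z-\mu|\ge T]\le 8\big((k\mu+k^2)/T^2\big)^{k/2}$ for all $T>0$.
\end{fact}

\section{Fooling products with hashed tables}\label{sec:tech}

We now prove the main technical lemma, which bounds the error of a reduction by a purely combinatorial quantity. Fix integers $k\geq 1$ and $q\geq 2$. For $h:[n]\to[t]$ and $A\subseteq[n]$ with $|A|\ge k$, let $\nu_h(A)$ be the number of distinct values among the $k$ smallest entries of the list $(h(i))_{i\in A}$. Put $c_h(A)=q^{1-\nu_h(A)}$, and put $c_h(A)=0$ if $|A|<k$.

\begin{lem}\label{lem:tech}
Let $H_1,\dots,H_n$ be $2k$-wise independent members of a pairwise independent family of maps $[q]\to[m]$. Let $h:[n]\to[t]$ be random, with $\E_h c_h(A)\le\kappa$ for every $A\subseteq[n]$. Let $y\in[q]^t$ be uniform, with $H$, $h$ and $y$ independent. Put $X_i=H_i(y_{h(i)})$. Then every $(m,n)$-Fourier shape satisfies
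\[
|\E f(X)-\E f|\le\sqrt{n\kappa}.
\]
\end{lem}

\begin{proof}
Fix $h$, and relabel the coordinates so that $h$ is nondecreasing. Let $g_i=f_i-\mu_i$. Expand $\prod_i(\mu_i+g_i)$, and group the terms with at least $k$ factors $g_i$ by the first $k$ of them:
\[
f=\sum_{|S|<k}\mu_{[n]\setminus S}\,g_S+\sum_{j=1}^nP_j\,f_{>j},
\qquad\text{where}\quad P_j=\sum_{|S|=k,\ \max S=j}\mu_{[j]\setminus S}\,g_S .
\]
For each fixed $y$ the string $X$ is $2k$-wise independent. So the first sum has expectation $\mu_{[n]}=\E f$.

Fix $j$ and write $y=(y',y'')$, where $y'$ consists of the $y_b$ with $b<h(j)$. Let $\bar P_j=\E_{y'}P_j(X)$. Since $f_{>j}(X)$ does not depend on $y'$,
\begin{equation}\label{eq:err}
\E f(X)-\E f=\sum_{j=1}^n\E\big[\bar P_j\,f_{>j}(X)\big].
\end{equation}
Let $\tilde y$ be obtained from $y$ by resampling $y'$, and let $\tilde X$ be the corresponding output with the same tables. Then $\E|\bar P_j|^2=\E[P_j(X)\overline{P_j(\tilde X)}]$.

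Fix $y$ and $\tilde y$. Any $2k$ of the pairs $(X_i,\tilde X_i)$ are independent. The two entries of a pair are uniform. They are equal if $y_{h(i)}=\tilde y_{h(i)}$ and independent otherwise. Hence, for sets $S,S'$ of size $k$, the expectation $\E_H[g_S(X)\overline{g_{S'}(\tilde X)}]$ vanishes unless $S=S'$ and $y,\tilde y$ agree on $h(S)$. In that case it equals $\prod_{i\in S}\sigma_i^2$. When $\max S=j$, they agree on $h(S)$ with probability $q^{1-|h(S)|}$. Therefore
\begin{equation}\label{eq:second}
\sum_{j=1}^n\E|\bar P_j|^2=\sum_{|S|=k}q^{1-|h(S)|}\prod_{i\in S}\sigma_i^2\prod_{i<\max S,\ i\notin S}|\mu_i|^2 .
\end{equation}

Let $A$ be a random set that contains each $i$ independently with probability $\sigma_i^2$. Since $|\mu_i|^2\le1-\sigma_i^2$, the product of the last two factors in \eqref{eq:second} is at most the probability that $S$ consists of the first $k$ elements of $A$. So \eqref{eq:second} is at most $\E_A c_h(A)$.

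Now $|f_{>j}|\le1$, so Cauchy--Schwarz bounds the absolute value of \eqref{eq:err} by $(n\E_Ac_h(A))^{1/2}$. The distribution of $A$ does not depend on $h$. Averaging over $h$ and using Jensen's inequality finishes the proof.
\end{proof}

\section{Alphabet and dimension reduction for Fourier shapes}

In this section we construct a single round of the generator.

\begin{thm}\label{thm:round}
There is a constant $B_0$ such that the following holds. For every power of two $\lambda\geq 1$ and every power of four $B\ge B_0$, there is an explicit reduction from $(B^2,\lambda B^2)$-shapes to $(B,\lambda B)$-shapes with error $(2^\lambda B)^{-6}$ and seed-length $O(\lambda+\log B)$.
\end{thm}

Throughout the section $B$ is sufficiently large, and
\[
n=\lambda B^2,\qquad W=\lambda\sqrt B,\qquad k=1200\lceil\lambda/\log B\rceil .
\]
Note that $\lambda/\log B\le k\le1200\lambda$, so that $2k\le n\le kB^3$.

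\subsection{A hash function that spreads the first elements of every set}

Let $\Gamma:[n]\times[D]\to[n]$ be given by Fact~\ref{fact:exp} with $\beta=B^{-3}$. Give each coordinate $i$ a label $(\tau_i,\rho_i)\in[B^2]\times[D]$. Define its \emph{level}, \emph{column} and \emph{bucket} by
\[
\lev(i)=\lceil\log\tau_i\rceil,\qquad \col(i)=\Gamma(i,\rho_i)\bmod W,\qquad h(i)=W\cdot\lev(i)+\col(i),
\]
where residues are taken in $[W]$. Buckets are thus ordered first by level. There are $(2\log B+1)W\le\lambda B$ of them. The expander is there to keep each label to $O(\log B)$ bits even when $\lambda$ is much larger than $B$.

\begin{lem}\label{lem:hash}
If the labels are $k$-wise independent, then for every $A\subseteq[n]$ with $|A|\ge k$,
\[
\Pr[\nu_h(A)\le k/2]\le B^{-k/40}.
\]
\end{lem}

\begin{proof}
Let $M=kB^{1/16}$, so that $M\ge\max\{2k,\lambda\}$. Let $j$ be the least level with $|A|2^j/B^2\ge M$, or the top level $2\log B$ if there is none. Put $p=2^j/B^2=\Pr[\lev(i)\le j]$. Then $p|A|\le2M$. For $j>0$ this follows from the choice of $j$, and for $j=0$ it holds because $p|A|\le\lambda$.

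Let $A'=\{i\in A:\lev(i)\le j\}$. If $p=1$ then $A'=A$. Otherwise $\E|A'|\ge M$, and Fact~\ref{fact:tail} with $T=\E|A'|/2$ applies. In both cases
\begin{equation}\label{eq:few}
\Pr[|A'|<k]\le 8\,(8B^{-1/16})^{k/2}.
\end{equation}

Suppose that $|A'|\ge k$ and $\nu_h(A)\le k/2$. The $k$ elements of $A$ with the smallest hash values then lie in $A'$ and occupy at most $k/2$ columns. So there are a set $S\subseteq A$ of size $k$ and a set $U\subseteq[W]$ of size $k/2$ such that $\lev(i)\le j$ and $\col(i)\in U$ for all $i\in S$.

For fixed $S$ and $U$, this event has probability $p^k\prod_{i\in S}\Pr[\col(i)\in U]$. Apply Fact~\ref{fact:exp} with $u=(n/k)\mathbf 1_S$, and with $v$ the indicator of the integers whose residue lies in $U$. This gives
\[
\frac1k\sum_{i\in S}\Pr[\col(i)\in U]\le\frac k{2W}+B^{-3}\sqrt{n/k}\le\frac{k}{2W}+B^{-3/2}\le\frac kW,
\]
where the last step uses $k/W\ge1/(\sqrt B\log B)$. By the AM--GM inequality, the product over $S$ is at most $(k/W)^k$. A union bound over $S$ and $U$ gives probability at most
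\[
\binom{|A|}{k}p^k\binom{W}{k/2}\Big(\frac kW\Big)^k\le\big(2eB^{1/16}\big)^k\Big(\frac{2ek}{W}\Big)^{k/2}\le\big(O(B^{-3/16})\big)^k,
\]
since $k/W\le1200B^{-1/2}$. Adding \eqref{eq:few} proves the lemma.
\end{proof}

\subsection{Analysis of the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put $Q=2^\lambda B$ and $q=B$. Use Fact~\ref{fact:kwise} twice, with independent seeds and $\xi=Q^{-7}$. The first string gives the $n$ labels, and is $\xi$-close to $k$-wise independent. The second gives affine tables $H_i:[B]\to[B^2]$, and is $\xi$-close to $2k$-wise independent. Set $R_s(y)_i=H_i(y_{h(i)})$. Both strings have alphabet size $B^{O(1)}$, and $n/k\le B^3$. So the seed-length is $O(k\log B+\log Q)=O(\lambda+\log B)$.

Replacing both strings by exactly $k$-wise and $2k$-wise independent ones changes the expectation of a shape by at most $4\xi$. After this change, Lemma~\ref{lem:hash} gives, for every $A$,
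\[
\E_hc_h(A)\le B^{-k/40}+B^{-k/2}\le2Q^{-15},
\]
because $B^{k/40}\ge\max\{2^\lambda,B\}^{30}\ge Q^{15}$. As $n\le Q^2$, Lemma~\ref{lem:tech} bounds the total error by $\sqrt{2Q^{-13}}+4Q^{-7}\le Q^{-6}$.
\end{proof}

\section{Putting the rounds together}

Fix a constant power of two $u_0\ge2$ with $2^{u_0}\ge B_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ be the least power of two with $2^{-\lambda}\le\eps/2$. Let $a\ge u_0$ be the least power of two with $2^a\ge\max\{m,n\}$ if $m$ is a power of two, and with $2^a\ge4mn/\eps$ otherwise. Pad to $(2^a,\lambda2^a)$-shapes, with error at most $\eps/2$.

Apply Theorem~\ref{thm:round} with $B=2^u$ for $u=a/2,a/4,\dots,u_0$. This leaves $(2^{u_0},\lambda2^{u_0})$-shapes, whose inputs we sample uniformly using $O(\lambda)$ bits. The rounds have total error at most $\sum_u2^{-6(\lambda+u)}\le\eps/2$.

Round $u$ costs $O(\lambda+u)$ bits. The rounds with $u\ge\lambda$ cost $O(a)$ in total, and there are at most $\log\min\{a,\lambda\}$ others. So the seed-length is
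\[
O\big(a+\lambda\log\min\{a,\lambda\}\big).
\]
Here $\lambda=O(\log(1/\eps))$ and $a=O(\log(mn/\eps))$, and $a=O(\log(mn))$ if $m$ is a power of two. This gives both bounds. To compute an output symbol, follow its index through the hash functions and then apply one table from each round.
\end{proof}

We will also need to stop the process early. Say that a $(2^a,2^a)$-shape has \emph{size} $a$.

\begin{lem}\label{lem:shrink}
Let $\Lambda\ge1$, and let $a\ge b$ be powers of two with $b\ge2\max\{u_0,\log(2\Lambda)\}$. There is an explicit reduction from size $a$ to size $b$ with error $2^{-\Lambda}$ and seed-length $O(\sum_u(\Lambda+u))$, where $u$ ranges over the powers of two in $[b/2,a/2]$.
\end{lem}

\begin{proof}
Take a power of two $\lambda\in[\Lambda,2\Lambda)$. Pad, and run the rounds $u=a/2,\dots,b/2$ as above. The result is a $(2^{b/2},\lambda2^{b/2})$-shape. It pads to size $b$ because $\lambda\le2^{b/2}$.
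\end{proof}

\section{A weighted generator with optimal seed-length}

\subsection{Squaring the error}

It matters in the next lemma that the bound on the weights is only squared. A higher power would make them grow too fast in the recursion.

\begin{lem}\label{lem:square}
Let $m,n$ be powers of two, $K\ge1$ and $\delta\le1$. Suppose $(\calG,w)$ is $K$-bounded, has seed-length $r$, and fools $(m,n)$-shapes with error $\delta$. Then there is a $2nK^2$-bounded weighted $\prg$ for these shapes with error $3n\delta^2$ and seed-length $r+O(\log(mnK/\delta))$. It makes at most two calls to $(\calG,w)$.
\end{lem}

\begin{proof}
Let $P_i=\E_s[w(s)f_{\le i}(\calG(s))]$ and $Q_i=\E_s[w(s)f_{>i}(\calG(s))]$, except that $P_0=Q_n=1$. Then $|P_{i-1}\mu_i-P_i|\le2\delta$ and $|Q_i-\mu_{>i}|\le\delta$. By telescoping,
\[
\E f=P_n+\sum_{i=1}^n(P_{i-1}\mu_i-P_i)\,\mu_{>i}.
\]
Replacing each $\mu_{>i}$ by $Q_i$ shows that $\E f$ is within $2n\delta^2$ of
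\begin{equation}\label{eq:newton}
\sum_{i=1}^nP_{i-1}\mu_iQ_i-\sum_{i=1}^{n-1}P_iQ_i .
\end{equation}
Each of these $2n-1$ terms is the expectation of $w(s)w(s')f(x)$ for independent seeds $s,s'$. Here $x$ is a prefix of $\calG(s)$, followed in the first sum by one uniform symbol, followed by a suffix of $\calG(s')$. If the prefix or suffix is empty, its weight is omitted.

Now take $s'=\Gamma(s,\rho)$, with $\Gamma$ from Fact~\ref{fact:exp} for $\beta=\delta^2/(2K^2)$. The factors depending on $s$ and on $s'$ are each bounded by $K$, so every term changes by at most $\delta^2/2$.

The new generator picks one of $2n$ indices uniformly. One index gets weight zero. Each other index selects a term of \eqref{eq:newton}. The generator outputs the string $x$ for that term, with its weight multiplied by $2n$ and by the sign of the term. The seed consists of $s$, $\rho$, the index and one symbol.
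\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $\lambda$ be the least power of two with $2^{-\lambda}\le\eps/3$, so that $\lambda\le4\log(1/\eps)$. Let $\eta$ be the largest number of the form $2^{-i}$ that is at most $\gamma/16$. If $\lambda$ is below a suitable constant or $\eta<\lambda^{-1/2}$, then $\log\lambda=O(\log(2/\gamma))$ and Theorem~\ref{thm:main} suffices. Assume otherwise.

Let $T=\lceil\log\log\lambda\rceil$. For $0\le j\le T$ put
\[
b_j=\eta\lambda4^{-j},\qquad \Lambda_j=(5-4\cdot2^{-j})\,2^{-j}\lambda .
\]
Then $\Lambda_0=\lambda$ and $2\Lambda_{j+1}-\Lambda_j=2\lambda4^{-j}\ge2b_j$. Each $b_j$ is a power of two and is at least $\sqrt\lambda/(4\log^2\lambda)$, so Lemma~\ref{lem:shrink} applies at these sizes.

By downward induction on $j$, we construct a $2^{4b_j}$-bounded weighted $\prg$ $\calG_j$ for size $b_j$ with error $2^{-\Lambda_j}$. For $\calG_T$ use Theorem~\ref{thm:main}. Since $\Lambda_T\le5\lambda/\log\lambda$, its seed-length is $O(\lambda)$.

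Given $\calG_{j+1}$, compose it with the reduction from size $b_j$ to size $b_{j+1}$ with error $2^{-\Lambda_{j+1}}$. This takes three rounds and $O(2^{-j}\lambda)$ bits. The result has error $\delta=2^{1-\Lambda_{j+1}}$ and is $K$-bounded for $K=2^{4b_{j+1}}=2^{b_j}$. Apply Lemma~\ref{lem:square} with $m=n=2^{b_j}$ to obtain $\calG_j$. Its error is at most
\[
12\cdot2^{b_j-2\Lambda_{j+1}}\le2^{2b_j-2\Lambda_{j+1}}\le2^{-\Lambda_j},
\]
its weights are at most $2^{1+3b_j}\le2^{4b_j}$, and it uses $O(2^{-j}\lambda)$ further bits.

Summing over $j$, the generator $\calG_0$ has seed-length $O(\lambda)$. It fools size $\eta\lambda$ with error $2^{-\lambda}$, and its weights are at most $2^{4\eta\lambda}\le\eps^{-\gamma}$. It makes at most $2^T=O(\log\lambda)$ calls to $\calG_T$, so it is explicit.

Finally, pad $(m,n)$-shapes with error $\eps/3$ to size $a$, where $a$ is a power of two with $\lambda\le a=O(\log(mn/\eps))$. Reduce to size $\eta\lambda$ with error $2^{-\lambda}$ by Lemma~\ref{lem:shrink}. The rounds with $u\ge\lambda$ cost $O(a)$ bits in total, and the other $\log(2/\eta)$ rounds cost $O(\lambda)$ bits each. Composing with $\calG_0$ gives the theorem.
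\end{proof}

\section{Sum-of-squares certificates for Fourier shapes}

In this section we prove Theorem~\ref{thm:sos}.

\subsection{A certificate for our generator}

\begin{proof}[Proof of Theorem~\ref{thm:sos}(1)]
Call a polynomial \emph{good} if, on the cube, it is a sum of squares of polynomials whose monomials contain at most one variable from each coordinate. Such polynomials have degree at most $n$ before squaring.

A reduction replaces the variables by $\phi'_{b,z}=\prod_{i:h(i)=b}\phi_{i,H_i(z)}$. The buckets are disjoint, so a good polynomial in $\phi'$ is good in $\phi$. It therefore suffices to check, for each step of the construction, that its error bound minus its error polynomial is good.

For the errors due to statistical distance, this follows from $1\pm f(x)=(1\pm f(x))^2/2$. For Lemma~\ref{lem:tech}, put $\zeta=\sqrt{\kappa/n}$. By \eqref{eq:err} and $f_{>j}^2=1$, with expectations now also over $h$,
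\[
\sqrt{n\kappa}-\big(\E f(X)-\E f\big)=\frac1{2\zeta}\sum_j\E\big(\bar P_j-\zeta f_{>j}(X)\big)^2+\frac1{2\zeta}\Big(\kappa-\sum_j\E\bar P_j^2\Big).
\]
The first term is good. On the cube $\sigma_i^2+\mu_i^2=1$, so \eqref{eq:second} gives
\[
\kappa-\sum_j\E\bar P_j^2=\sum_{A\subseteq[n]}\big(\kappa-\E_hc_h(A)\big)\prod_{i\in A}\sigma_i^2\prod_{i\notin A}\mu_i^2 .
\]
The coefficients are nonnegative and $\sigma_i^2=\E_a(\phi_{i,a}-\mu_i)^2$, so this is good too.
\end{proof}

\subsection{A lower bound for all generators}

Setting all variables of some coordinates to $1$ turns a certificate for $\calG$ into one for its projection onto the other coordinates. So we may assume $n=\lceil L^{1/3}\rceil$. Put $d=\lfloor2^{\sqrt L}\rfloor$ and $\alpha=L/100$. Let $X$ be the output of a $\prg$ with seed-length $r\le L\log L/600$. We show that it has no degree-$d$ certificate for error $2^{-L}$.

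\begin{lem}\label{lem:flat}
There are a set $S\subseteq[n]$ of size $k\ge L^{1/6}$ and a set $E\subseteq[m]^S$ of at most $2^r$ words such that $\Pr[X_S\in E]\ge2^{-n}$ and the following holds. For every nonempty $T\subseteq S$, at most $(k/|T|)^\alpha$ words of $E$ take any given values on $T$.
\end{lem}

\begin{proof}
For each output $x$, choose a nonempty set $S(x)$ that maximizes $|S|^\alpha\Pr[X_S=x_S]$. Comparing with $S=[n]$ gives $|S(x)|\ge n2^{-r/\alpha}\ge L^{1/6}$. Fix $S$ with $\Pr[S(X)=S]\ge2^{-n}$, and let $E=\{x_S:S(x)=S\}$. By maximality, every $z\in E$ satisfies $\Pr[X_S=z\mid X_T=z_T]\ge(|T|/k)^\alpha$. This gives the last claim.
\end{proof}

Identify a word $z\in[m]^S$ with its set of $k$ variables $\{\phi_{i,z_i}:i\in S\}$. Call a nonempty set of words $J$ \emph{crowded} if $|\bigcup J|<\frac k4(3|J|+1)$. A single word is not crowded.

\begin{lem}\label{lem:expand}
There is a set $E'\subseteq E$ with $\Pr[X_S\in E']\ge2^{-L/2}$ that has no crowded subset of size at most $4d$.
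\end{lem}

\begin{proof}
We first count the minimal crowded sets $J\subseteq E$ of size $j\le4d$ that contain a given word $z_0$. Order $J$ starting from $z_0$, always choosing next a word with the most variables already covered. For $z\ne z_0$, let $\beta_zk$ be the number of variables of $z$ that are covered when it is chosen.

Suppose that exactly $u\ge1$ words have $\beta_z\le\beta$. Cut the order just before each of them. This gives $u+1$ segments, none of which is crowded, by minimality. By the greedy rule, each word shares at most $\beta k$ variables with the union of the segments before its own. Hence
\[
\frac k4(3j+1)>\Big|\bigcup J\Big|\ge\frac k4(3j+u+1)-\beta kj ,
\]
which gives $u<4\beta j$. So the $u$th smallest of the $\beta_z$ exceeds $u/(4j)$, for every $u$. It follows that
\[
\prod_{z\ne z_0}\frac1{\beta_z}\le\frac{(4j)^{j-1}}{(j-1)!}\le(4e)^{j-1}.
\]

To describe $J$, record for each word $z\ne z_0$ and each position either an earlier word with the same variable, or that there is none. There are at most $j^{k(j-1)}$ such records. Given the record and the earlier words, Lemma~\ref{lem:flat} leaves at most $\beta_z^{-\alpha}$ choices for $z$. Since $k\log j=O(L^{5/6})$ and $\alpha\log(4e)<L/25$, the number of sets $J$ is at most
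\[
\big(j^k(4e)^\alpha\big)^{j-1}\le2^{(j-1)L/10}.
\]

Now keep each word of $E$ independently with probability $2^{-L/5}$. Then delete every word that lies in a minimal crowded set of at most $4d$ kept words. Given that a word is kept, it is deleted with probability at most $\sum_{j\ge2}2^{-(j-1)L/10}\le1/2$. So for some outcome, the surviving set $E'$ has $\Pr[X_S\in E']\ge2^{-n-L/5-1}\ge2^{-L/2}$. Every crowded set contains a minimal one, so $E'$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sos}(2)]
Set the variables of the coordinates outside $S$ to $1$. For $J\subseteq E'$, let $\partial J$ be the set of variables that lie in an odd number of words of $J$. If $|J|\le4d$, then counting the variables that lie in exactly one word gives
\begin{equation}\label{eq:boundary}
|\partial J|\ge2\Big|\bigcup J\Big|-k|J|\ge k|J|/2\ge|J| .
\end{equation}
Let $\mathcal Z=\{\partial J:J\subseteq E',\ |J|\le2d\}$. Define a linear functional $\tilde{\mathbb E}$ on multilinear polynomials by giving the monomial with variable set $V$ the value $1$ if $V\in\mathcal Z$, and $0$ otherwise. Then $\tilde{\mathbb E}1=1$.

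By \eqref{eq:boundary}, if $V_1,V_2\in\mathcal Z$ and $|V_1\triangle V_2|\le2d$, then $V_1\triangle V_2\in\mathcal Z$. So the relation $V\triangle V'\in\mathcal Z$ is an equivalence relation on sets of at most $d$ variables. For a polynomial $p$ of degree at most $d$ with multilinear coefficients $\hat p(V)$, we get
\[
\tilde{\mathbb E}\,p^2=\sum_{\text{classes }\mathcal C}\Big(\sum_{V\in\mathcal C}\hat p(V)\Big)^2\ge0 .
\]
A degree-$d$ certificate would therefore imply $\tilde{\mathbb E}\Delta_{\calG}\le2^{-L}$.

On the other hand, every word of $E'$ lies in $\mathcal Z$. By \eqref{eq:boundary}, any word in $\mathcal Z$ equals $\partial J$ for some $J$ of size one or two, so there are at most $2^{2r}$ such words. Since $kL\ge L^{7/6}\ge2r+L$,
\[
\tilde{\mathbb E}\Delta_{\calG}\ge2^{-L/2}-2^{2r}/m^k\ge2^{-L/2}-2^{-L}>2^{-L}.
\]
So no such certificate exists.
\end{proof}

\section{Applications of $\prg$s for Fourier shapes}

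We use the Fourier-analytic reductions of \cite{GKM15}, stated so that they also cover weighted generators.

\begin{lem}\label{lem:transfer}
If a weighted $\prg$ fools $(m,n)$-Fourier shapes with error $\delta$, then it fools generalized halfspaces with error $O(mn\log(mn))\,\delta$. It also fools every Boolean function of $\sum_ig_i(x_i)\bmod M$, for integer-valued $g_i$, with error $\sqrt M\delta$.
\end{lem}

\begin{proof}
The error is linear in the test. So it suffices to write each test as a combination of shapes whose coefficients have small total absolute value.

A generalized halfspace is a halfspace in the $mn$ indicators of the events $x_i=a$. By \cite{MTT61}, we may take the $g_i$ to be integer-valued, with $z=\sum_ig_i(x_i)$ always in $[-N,N]$ for some $N=(mn)^{O(mn)}$. Then
\[
\mathbf 1[z\ge\theta]=\int_0^1F(\alpha)\,e^{2\pi\mathrm i\alpha z}\,d\alpha,
\qquad F(\alpha)=\sum_{|j|\le N,\ j\ge\theta}e^{-2\pi\mathrm i\alpha j}.
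\]
Since $|F(\alpha)|=O(\min\{N,1/\alpha+1/(1-\alpha)\})$, we have $\int_0^1|F|=O(\log N)$.

For the second claim, the Fourier coefficients of a Boolean function on $\mathbb Z_M$ have total absolute value at most $\sqrt M$, by Parseval and Cauchy--Schwarz.
\end{proof}

\subsection{Proofs of the corollaries}

Applying Lemma~\ref{lem:transfer} to the whole generator would lose the optimal dependence on $n$ for halfspaces. We apply it to each round instead.

\begin{proof}[Proof of Corollary~\ref{cor:half}]
If $g$ is a generalized halfspace, then so is $g\circ R_s$. It therefore suffices to add up the errors of the steps in the proof of Theorem~\ref{thm:main}. Padding contributes at most $\eps/2$.

Consider the round with $B=2^u$, and put $Q=2^{\lambda+u}$. The map $(s,y)\mapsto R_s(y)$ fools $(B^2,\lambda B^2)$-shapes with error $Q^{-6}$. By Lemma~\ref{lem:transfer}, it fools generalized halfspaces with error $O(Q^4\log Q)\,Q^{-6}$. This is at most $Q^{-1}$, as we may take $B_0$ large. These errors sum to at most $2^{-\lambda}\le\eps/2$.
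\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:mod} and~\ref{cor:weighted}]
A combinatorial shape is a Boolean function of a sum modulo $n+1$. By Lemma~\ref{lem:transfer}, it suffices to fool Fourier shapes with error $\eps/\sqrt M$ for modular tests, $\eps/\sqrt{n+1}$ for combinatorial shapes, and $\eps/O(mn\log(mn))$ for generalized halfspaces. Use Theorem~\ref{thm:main} for Corollary~\ref{cor:mod}, and Theorem~\ref{thm:weighted} with $\gamma=1$ for Corollary~\ref{cor:weighted}.
\end{proof}

\appendix
\section{Proofs from Section~\ref{sec:prelims}}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:kwise}]
View a string as $n\log q$ bits. Let $\mathcal T$ be the set of nontrivial parities that involve at most $k$ symbols, so that $|\mathcal T|\le\binom nkq^k\le(eqn/k)^k$. By \cite{NN93,AGHP92}, one can explicitly sample a distribution $\mathcal D$ under which every nontrivial parity has bias at most $\xi/|\mathcal T|$, using $O(\log(n|\mathcal T|\log q/\xi))$ bits. This is within the stated bound.

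Let $b_\chi=\E_{\mathcal D}\chi$, and let $\mathcal U$ be the uniform distribution. As in \cite{AGM03}, consider the nonnegative measure
\[
\mathcal D+\sum_{\chi\in\mathcal T}\big(|b_\chi|-b_\chi\chi\big)\,\mathcal U .
\]
Every parity in $\mathcal T$ has integral zero against it, so its normalization is $k$-wise independent. The added mass is $\sum_\chi|b_\chi|\le\xi$, which bounds the statistical distance between the normalization and $\mathcal D$.
\end{proof}

\end{document}
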